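\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title[The virtual Nielsen realization problem]{The virtual Nielsen realization problem for $K3$ surfaces and other simply-connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Nielsen realization problem in dimension $4$ up to finite index. First, we find a subgroup $\Z^3$ of the mapping class group of a $K3$ surface which is realized by homeomorphisms, although none of its finite index subgroups is the monodromy of a smooth bundle. A similar free abelian group of isometries exists for every indefinite simply-connected $4$-manifold with $|\sigma|>8$. Second, we show that this bound is sharp: for $n\le 9$, a finite index subgroup of the topological mapping class group of $\CP\# n\CPb$ acts by diffeomorphisms. Third, we prove that when $b_2\ge 8$ these are the only indefinite homeomorphism types with this property, and that only finitely many indefinite types have it up to coherent homotopy.
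\end{abstract}

\maketitle

\section{Introduction}

This paper concerns obstructions to Nielsen realization in dimension $4$ which survive passage to a subgroup of finite index.

Let $X$ be a closed, oriented, simply-connected smooth $4$-manifold with intersection lattice $L=H^2(X;\Z)$ and signature $\sigma=b_+-b_-$. We identify $L$ with $H_2(X;\Z)$. Write $Diff(X)$ and $Homeo(X)$ for the orientation preserving groups, and put $Mod(X)=\pi_0(Diff(X))$. Recall that $\pi_0(Homeo(X))=Aut(L)$ \cite{fre,per,qui}. We say that a subgroup $G\subset Aut(L)$ is
\begin{itemize}
\item \emph{realized by diffeomorphisms} (or \emph{by homeomorphisms}) if its inclusion lifts to a homomorphism to $Diff(X)$ (or to $Homeo(X)$);
\item \emph{realized by a family} if its inclusion is the monodromy of a smooth $X$-bundle over $BG$.
\end{itemize}
The second condition is also called homotopy coherent realization. It follows from realization by diffeomorphisms, by the Borel construction. A property holds \emph{virtually} if it holds for some subgroup of finite index.

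For a $K3$ surface, let $\Gamma\subset Aut(L)$ be the image of $Mod(X)$. It consists of the isometries preserving the orientation of $H^+(X)$. Baraglia and Konno \cite{bk} constructed a section $s:\Gamma\to Mod(X)$, and found a mapping class of order two which is realized by a topological involution but not by a smooth one. Farb and Looijenga \cite{fl} then settled the problem for involutions, and Lin and Sha \cite{ls} obstructed homotopy coherent realization of certain classes of order two. These obstructions say nothing about torsion-free subgroups. Giansiracusa, Kupers and Tshishiku \cite{gkt} proved that $\Gamma$ is not virtually realized by diffeomorphisms. Their proof uses Bott vanishing, so it applies only to flat bundles, and it gives no information about homeomorphisms. Our first result separates the two categories with a free abelian group.

\begin{theorem}\label{thm:k3}
Let $X$ be a $K3$ surface. There is a subgroup $A\cong\Z^3$ of $\Gamma$ which is realized by homeomorphisms, but is not virtually realized by a family. In particular:
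\begin{enumerate}
\item no finite index subgroup of $s(A)\subset Mod(X)$ lifts to $Diff(X)$;
\item $BDiff(X)\to BMod(X)$ has no section over any finite index subgroup of $Mod(X)$;
\item there is a flat topological $K3$ bundle over $T^3$ which is not smoothable over any finite cover.
\end{enumerate}
\end{theorem}

The rank is optimal. The section $s$ shows that any subgroup of $\Gamma$ with a $2$-dimensional classifying space is realized by a family. Theorem \ref{thm:k3} is a case of the following.

\begin{theorem}\label{thm:general}
Suppose that $X$ is indefinite and $|\sigma|>8$. Put $k=\min(b_+,b_-)$. There is a subgroup $A\cong\Z^k$ of $Aut(L)$ which is realized by homeomorphisms, but is not virtually realized by a family, for any smooth structure on $X$.
\end{theorem}

For $k=1$ this is the phenomenon discovered by Friedman and Morgan \cite{fm}. For $k=2$, compare the non-splitting theorem of Baraglia \cite{bar3}. Non-smoothable bundles over tori were constructed from homeomorphisms with disjoint supports by Nakamura \cite{nak}, by Kato, Konno and Nakamura \cite{kkn}, and by Baraglia \cite{bar1}, who treated the same range $|\sigma|>8$. In those examples the action on cohomology has finite image, and the obstruction vanishes on a finite cover. We use isometries of infinite order, and solve the Seiberg--Witten equations over the universal cover of the torus, for a spin$^c$ structure which the monodromy does not preserve. The degree argument is close in spirit to Konno's work on configurations of surfaces \cite{kon}. For $K3$, the spin$^c$ structure is one of those used by Baraglia in \cite{bar2}.

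The bound on the signature cannot be improved. Just below it, the whole group $Aut(L)$ virtually acts.

\begin{theorem}\label{thm:rational}
Let $X=\CP\#n\CPb$ with $n\le 9$. Then $Aut(L)$ is virtually realized by diffeomorphisms.
\end{theorem}

Passing to finite index is necessary already for $n=2$, by work of Lee \cite{lee}. If $X$ is definite then $Aut(L)$ is finite, and the virtual problem is trivial. Our last theorem shows that there are few other positive cases.

\begin{theorem}\label{thm:class}
Suppose that $1\le b_+\le b_-$.
\begin{enumerate}
\item If $Aut(L)$ is virtually realized by diffeomorphisms, then either $b_+=1$ and $b_-\le 9$, or $(b_+,b_-)$ is one of $(2,2)$, $(2,3)$, $(2,4)$, $(2,5)$, $(3,3)$.
\item Up to homeomorphism, there are only finitely many such $X$ for which $Aut(L)$ is virtually realized by a family.
\end{enumerate}
\end{theorem}

For $b_+\ge2$, part (1) is obtained from the method of Morita \cite{mor} and of \cite{gkt}, together with a theorem of Brown, Fisher and Hurtado \cite{bfh}. Part (2) needs a different argument, since the bundles are not flat.

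\begin{corollary}\label{cor}
An indefinite, closed, simply-connected $4$-manifold with $b_2\ge8$ has a smooth structure for which $Aut(L)$ is virtually realized by diffeomorphisms if and only if it is homeomorphic, up to orientation, to $\CP\#n\CPb$ with $n=7,8$ or $9$.
\end{corollary}

We do not decide the five exceptional pairs in Theorem \ref{thm:class}. Nor do we decide whether $\Gamma$ itself is virtually realized by homeomorphisms of $K3$.

\section{A wall-crossing obstruction over $T^k$}

In this section $k=b_+(X)\ge1$ and $L_\R=L\otimes\R$.

\begin{definition}\label{def:system}
A \emph{wall system} consists of:
\begin{itemize}
\item a characteristic vector $K\in L$ with $K^2=\sigma+8$;
\item mutually orthogonal planes $N_1,\dots,N_k\subset L_\R$ of signature $(1,1)$, such that the orthogonal projection of $K$ to each $N_i$ has negative square;
\item isometries $a_1,\dots,a_k\in Aut(L)$, where $a_i$ is the identity on $N_i^\perp$ and has eigenvalues $\lambda_i^{\pm1}$ on $N_i$, with $\lambda_i>1$.
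\end{itemize}
\end{definition}

\begin{proposition}\label{prop:wall}
For any wall system, the group $A=\langle a_1,\dots,a_k\rangle\cong\Z^k$ is not virtually realized by a family.
\end{proposition}

Choose an orthogonal basis $\epsilon_i,\nu_i$ of $N_i$ with $\epsilon_i^2=1$ and $\nu_i^2=-1$, such that the projection of $K$ is $c_i\nu_i$. Then $c_i\ne0$. Let $b=(b_1,\dots,b_k)\in\R^k$ act on $N_i$ by the hyperbolic rotation with parameter $b_i$, and trivially on $(\bigoplus N_i)^\perp$. This exhibits $A$ as a lattice in $\R^k$.

Let $Gr$ be the contractible space of positive definite $k$-planes in $L_\R$. For $P\in Gr$ and $x\in L_\R$, write $x^+_P$ for the projection of $x$ to $P$. Then
\[
\|x\|_P^2=2(x_P^+)^2-x^2
\]
defines a Euclidean norm on $L_\R$. Fix a trivialization of the tautological bundle over $Gr$, so that we may regard $K_P^+$ as a vector in $\R^k$.

\begin{lemma}\label{lem:degree}
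Let $A'\subset A$ have finite index, and let $P:\R^k\to Gr$ be continuous and $A'$-equivariant. Then $(K^+_{P(b)})^2\to\infty$ as $|b|\to\infty$. On every sufficiently large ball, the map $b\mapsto K^+_{P(b)}$ has degree $\pm1$ about the origin.
\end{lemma}

\begin{proof}
Let $P_0(b)$ be the plane with orthonormal basis $\cosh(b_i)\epsilon_i+\sinh(b_i)\nu_i$, for $1\le i\le k$. The map $P_0$ is equivariant. In this basis,
\[
K^+_{P_0(b)}=(-c_1\sinh b_1,\dots,-c_k\sinh b_k).
\]
So the lemma holds for $P_0$.

Equivariant maps are sections of a bundle over $\R^k/A'$ with contractible fibre $Gr$. Hence there is an equivariant homotopy $P_t$ from $P_0$ to $P_1=P$. By equivariance and compactness of $(\R^k/A')\times[0,1]$, there is a constant $c>0$ such that
\[
\|x\|_{P_t(b)}\ge c\,\|x\|_{P_0(b)}\quad\text{for all }x,b,t.
\]
Taking $x=K$, we see that $(K^+_{P_t(b)})^2\to\infty$ as $|b|\to\infty$, uniformly in $t$. In particular the homotopy has no zeros on a large sphere, and so it preserves the degree.
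\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wall}]
Suppose that a finite index subgroup $A'$ is the monodromy of a smooth $X$-bundle over $BA'=\R^k/A'$. Choose a fibrewise metric, pull the bundle back to $\R^k$ and trivialize it. We obtain metrics $g_b$ on $X$, for $b\in\R^k$. Their volumes and scalar curvatures are uniformly bounded, and $P(b)=H^+_{g_b}(X)$ is an $A'$-equivariant map to $Gr$.

Consider the spin$^c$ structure on $X$ with first Chern class $K$, and the Seiberg--Witten equations
\[
D_\nabla\phi=0,\qquad F_\nabla^+=q(\phi)+i\eta_b
\]
for the metric $g_b$. Here $\eta_b$ is a self-dual form with $\sup|\eta_b|\le1$, which need not depend equivariantly on $b$. The Weitzenb\"ock formula bounds $\sup|\phi|$ in terms of the scalar curvature and $\sup|\eta_b|$ \cite[Chapter 5]{morg}. Therefore every solution, reducible or not, satisfies
\[
4\pi^2(K^+_{P(b)})^2\le\|F_\nabla^+\|_{L^2}^2\le C,
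\]
with $C$ independent of $b$ and $\eta_b$. By Lemma \ref{lem:degree} we can choose a closed ball $D\subset\R^k$ such that there are no solutions over $\partial D$, for any of these perturbations.

There is a reducible solution over $b$, unique up to gauge, exactly when
\[
\xi(b)=2\pi K^+_{P(b)}+\eta_b^h
\]
vanishes, where $\eta_b^h$ is the harmonic part of $\eta_b$. The second term is uniformly bounded. So if $D$ is large enough, Lemma \ref{lem:degree} shows that $\xi$ has degree $\pm1$ on $D$.

We finish with the usual wall-crossing argument for families (see \cite{ll}). The Dirac operator has complex index $(K^2-\sigma)/8=1$. For a generic family $\{\eta_b\}_{b\in D}$, the following hold.
\begin{itemize}
\item The zeros of $\xi$ are transverse, and so their number is odd.
\item At each reducible solution the Dirac operator is surjective, with kernel $\mathbb{C}$. This is arranged by changing $\eta_b$ by a small form in the image of $d^+$, which moves the connection and leaves $\xi$ unchanged.
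\item The irreducible solutions over $D$, modulo gauge, form a manifold of dimension $k+(2-1-b_+)=1$.
\end{itemize}
By the first two properties, each reducible solution has a neighbourhood in the parametrized moduli space of the form $\mathbb{C}/S^1=[0,\infty)$. The parametrized moduli space is compact, and it is empty over $\partial D$. It is therefore a compact $1$-manifold with an odd number of boundary points, which is impossible.
\end{proof}

\section{Proof of Theorems \ref{thm:k3} and \ref{thm:general}}

Orient $X$ so that $\sigma\le-9$, and hence $k=b_+$. We first construct a wall system, and then realize it by homeomorphisms.

\begin{lemma}\label{lem:lattice}
There is a wall system for which each $N_i$ is spanned by an even sublattice $M_i\subset L$ of odd discriminant, $M=\bigoplus M_i$ is primitive in $L$, and $a_i$ preserves $M_i$ and acts trivially on $M_i^*/M_i$.
\end{lemma}

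\begin{proof}
Let $U_i$ be a hyperbolic plane with standard basis $e_i,f_i$, and let $E_8$ be negative definite. By the classification of indefinite unimodular lattices,
\[
L=U_1\oplus\dots\oplus U_k\oplus Q,
\]
where $Q=E_8\oplus\langle-1\rangle^{r}$ with $r\ge1$, or $Q=E_8^{\,j}$ with $j\ge2$. In the first case let $K$ be the sum of the generators of the summands $\langle-1\rangle$. In the second case choose a root in each of $j-1$ of the summands, and let $K$ be twice their sum. In both cases $K\in Q$ is characteristic and $K^2=\sigma+8<0$.

Write $U_{<i}=U_1\oplus\dots\oplus U_{i-1}$. Suppose that we have found mutually orthogonal lattices $M_1,\dots,M_{i-1}\subset U_{<i}\oplus Q$ of signature $(1,1)$, whose sum $M_{<i}$ projects isomorphically onto $U_{<i}$. Since $U_{<i}$ is unimodular, there is an $x\in U_{<i}$ such that $w=x+K$ is orthogonal to $M_{<i}$. We have $K\cdot w=K^2\neq0$. The orthogonal complement of $M_{<i}$ in $U_{<i}\oplus Q$ is negative definite, so $m=-w^2$ is positive.

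The integers $1+8m$ and $1+32m$ are not both squares. Indeed, if they were $\alpha^2$ and $\beta^2$ with $\alpha,\beta>0$, then $(2\alpha-\beta)(2\alpha+\beta)=3$, which forces $m=0$. We can thus choose $w_i\in\{2w,4w\}$ so that $1-2w_i^2$ is not a square. Let $M_i$ be spanned by
\[
u_i=e_i+f_i,\qquad v_i=f_i+w_i.
\]
Its Gram matrix is $\left(\begin{smallmatrix}2&1\\1&w_i^2\end{smallmatrix}\right)$. So $M_i$ is even, has signature $(1,1)$, and has odd non-square discriminant $1-2w_i^2$. It is orthogonal to $M_{<i}$, and $M_{<i}\oplus M_i$ projects isomorphically onto $U_{<i}\oplus U_i$. This completes the induction. The projection property implies that $M$ is primitive.

We have $K\cdot u_i=0$ and $K\cdot v_i\ne0$. So the projection of $K$ to $N_i=M_i\otimes\R$ is non-zero and orthogonal to a positive vector. Hence it has negative square.

By Pell's equation, $M_i$ has an isometry of infinite order. A suitable power has positive eigenvalues and acts trivially on $M_i^*/M_i$. This power extends by the identity on $M_i^\perp$ to an isometry $a_i$ of $L$.
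\end{proof}

\begin{lemma}\label{lem:homeo}
The isometries $a_1,\dots,a_k$ are induced by homeomorphisms of $X$ with pairwise disjoint supports.
\end{lemma}

\begin{proof}
Extend $u_1,v_1,\dots,u_k,v_k$ to a basis of $L$. Choose a framed link in $S^3$ whose linking matrix is the Gram matrix of this basis. As the $M_i$ are mutually orthogonal, we may assume that the $k$ two-component sublinks corresponding to the $M_i$ lie in disjoint balls. Attach $2$-handles to $B^4$ along the link. The boundary is a homology sphere, and we cap it off with a contractible topological manifold \cite{fre}. The result is a closed simply-connected topological manifold $X'$ with intersection lattice $L$.

We next arrange that $X'$ has zero Kirby--Siebenmann invariant. If $L$ is even, this invariant is determined by $\sigma$, and so it agrees with that of $X$. Suppose that $L$ is odd. Then $M$ contains no characteristic vector of $L$: such a vector would lie in $M\cap2M^*=2M$, because $M$ is even of odd discriminant. Hence the characteristic sublink has a component other than the $u_i$ and $v_i$. Tying a trefoil into that component changes the Rokhlin invariant of the boundary, and so changes the Kirby--Siebenmann invariant of $X'$. Thus we may assume that it vanishes. By Freedman's classification \cite{fre}, there is a homeomorphism $X'\cong X$ inducing the given identification of lattices.

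The handles corresponding to $M$ form a boundary connected sum. So $X$ contains disjoint, compact, simply-connected, collared submanifolds $W_1,\dots,W_k$ with $H_2(W_i;\Z)=M_i$. The group $H_1(\partial W_i;\Z)=M_i^*/M_i$ has odd order.

We now use a theorem of Boyer \cite{boy} (see also \cite{op}). Let $W$ be a compact simply-connected $4$-manifold whose boundary is a $\Z/2$-homology sphere. Then every isometry of $H_2(W;\Z)$ acting trivially on $H_1(\partial W;\Z)$ is induced by a homeomorphism which is the identity on $\partial W$. Apply this to $a_i$ and $W_i$, and extend the homeomorphism by the identity to $X$. Rationally, $M_i^\perp$ is carried by the complement of $W_i$, so the extension induces $a_i$ on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The homeomorphisms of Lemma \ref{lem:homeo} commute, so they realize $A$. The definition of a wall system involves only $L$. Hence Proposition \ref{prop:wall} applies to every smooth structure on $X$.
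\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k3}]
Here $k=3$ and $\sigma=-16$. The $a_i$ lie in the identity component of $O(L_\R)$, so $A\subset\Gamma$. The first assertion is now Theorem \ref{thm:general}. A lift as in (1) would realize a finite index subgroup of $A$ by a family. So would a section as in (2), after restricting it to the intersection of the subgroup with $s(A)$. For (3), take the Borel construction of the topological action of $A$.
\end{proof}

\begin{remark}
The inclusion of $Diff(X)$ into the group of $\mathcal{C}^1$-diffeomorphisms is a weak equivalence. So $A$ is not virtually realized by $\mathcal{C}^1$-diffeomorphisms either.
\end{remark}

\section{Proof of Theorem \ref{thm:rational}}

For $n\le1$ the group $Aut(L)$ is finite, so we assume that $2\le n\le9$. For $n\le8$, give $X$ the structure of a del Pezzo surface. For $n=9$, give it the structure of a rational elliptic surface with a section and with irreducible fibres. In either case the anticanonical class $-K_X$ is nef, and every irreducible curve of negative square is an exceptional curve. Let $\mathcal{E}$ be the set of exceptional curves. For $E\in\mathcal{E}$, put
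\[
r_E(x)=x+2(x\cdot E)E,
\]
and let $W\subset Aut(L)$ be generated by these reflections.

For $n\le8$ the set $\mathcal{E}$ is finite, and we let $T$ be the trivial group. For $n=9$ the set $\mathcal{E}$ consists of the sections, and we let $T\cong\Z^8$ be the Mordell--Weil group. It acts on $X$ by automorphisms, and simply transitively on $\mathcal{E}$ \cite{ss}. In particular $T$ embeds in $Aut(L)$.

The following description of $Aut(L)$ is essentially classical. For $n\le8$ the polyhedra which occur are those of \cite{pv}.

\begin{lemma}\label{lem:coxeter}
The group $W$ has the presentation
\[
W=\langle\, r_E\ \mid\ r_E^2=1,\ \ r_Er_{E'}=r_{E'}r_E\text{ whenever }E\cap E'=\emptyset\,\rangle.
\]
The subgroup of $Aut(L)$ generated by $W$ and $T$ is a semidirect product $W\rtimes T$, and it has finite index.
\end{lemma}

\begin{proof}
Let $\mathbb{H}^n$ be the sheet of $\{x\in L_\R\mid x^2=1\}$ which contains the normalized ample classes. Let $O^+\subset Aut(L)$ be its stabilizer, which has index two. The hyperplanes $e^\perp$, for $e\in L$ with $e^2=-1$, form a locally finite $O^+$-invariant arrangement. Put
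\[
\Pi=\{x\in\mathbb{H}^n\mid x\cdot E\ge0\text{ for all }E\in\mathcal{E}\}.
\]
An interior point of $\Pi$ is positive on every irreducible curve. For curves of non-negative square this follows from the Hodge index theorem.

Suppose that $e^2=-1$. Then $K_X\cdot e$ is odd, and after changing the sign of $e$ we have $K_X\cdot e\le-1$. The class $K_X-e$ is not effective, since it is negative on the nef class $-K_X$. So Riemann--Roch gives
\[
h^0(e)\ge1+\tfrac12(e^2-K_X\cdot e)\ge1.
\]
Thus $e$ is effective, and $e^\perp$ misses the interior of $\Pi$. It follows that $\Pi$ is a chamber of the arrangement.

Each $E\in\mathcal{E}$ defines a facet of $\Pi$. Indeed, if $x$ is ample, then $x+(x\cdot E)E$ has positive square, is orthogonal to $E$, and is positive on all other members of $\mathcal{E}$. Two of these hyperplanes are orthogonal if $E\cdot E'=0$, and do not meet in $\mathbb{H}^n$ if $E\cdot E'\ge1$. The theory of discrete reflection groups \cite{vin} now gives the presentation of $W$. It also gives $O^+=W\rtimes S$, where $S$ is the stabilizer of $\Pi$.

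The group $S$ permutes $\mathcal{E}$. Since $\mathcal{E}$ spans $L_\R$ and $K_X\cdot E=-1$ for all $E$, it fixes $K_X$. If $n\le8$, then $K_X^2>0$, and so $S$ is finite. If $n=9$, the stabilizer of $K_X$ acts on the definite lattice $K_X^\perp/\Z K_X$ of rank $8$, and the kernel of this action embeds in $\Z^8$. Hence $T\subset S$ has finite index.
\end{proof}

A tubular neighbourhood of $E$ is the complement of a ball in $\CPb$. Isotope complex conjugation to be the identity near that ball. This gives a diffeomorphism $t_E$ of $X$ which is supported in the neighbourhood and induces $r_E$.

\begin{lemma}\label{lem:twists}
The $t_E$ can be chosen so that $\tau t_E\tau^{-1}=t_{\tau E}$ for all $\tau\in T$, and so that $t_E$ and $t_{E'}$ commute whenever $E\cap E'=\emptyset$. Moreover, there are a finite index subgroup $T'\subset T$ and a $T'$-invariant colouring of $\mathcal{E}$ by finitely many colours, in which disjoint curves have different colours.
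\end{lemma}

\begin{proof}
For $n\le8$, use sufficiently thin neighbourhoods, and give each curve its own colour.

For $n=9$, fix a section $E_0$. Only finitely many sections are disjoint from $E_0$, since they become exceptional curves on the del Pezzo surface obtained by contracting $E_0$. So the set $F=\{\tau\in T\mid\tau E_0\cap E_0=\emptyset\}$ is finite. Choose $t_{E_0}$ with support so close to $E_0$ that it is disjoint from its translates by $F$, and put $t_{\tau E_0}=\tau t_{E_0}\tau^{-1}$. Finally, choose a finite index subgroup $T'$ disjoint from $F$, and colour each section by its $T'$-orbit.
\end{proof}

The $t_E$ are not involutions, so they define an action of an Artin group rather than of $W$. To return to $W$ we use a device of Davis and Januszkiewicz \cite{dj} and of Crisp and Wiest \cite{cw}.

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Let
\[
R=\langle\, x_E\ \mid\ x_Ex_{E'}=x_{E'}x_E\text{ whenever }E\cap E'=\emptyset\,\rangle.
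\]
By Lemma \ref{lem:twists}, sending $x_E$ to $t_E$ defines a homomorphism
\[
\theta:R\rtimes T'\to Diff(X).
\]

Let $C$ be the finite $\Z/2$-vector space with basis the set of colours, written multiplicatively. Let $c_E\in C$ be the colour of $E$. A colour acts on $R$ by inverting the generators of that colour and fixing the others. In $R\rtimes C$ we have $(x_Ec_E)^2=x_Ex_E^{-1}=1$. If $E$ and $E'$ are disjoint, then their colours differ, so $x_Ec_E$ commutes with $x_{E'}c_{E'}$. By Lemma \ref{lem:coxeter} we obtain a homomorphism
\[
\psi:W\to R\rtimes C,\qquad r_E\mapsto x_Ec_E.
\]
It is $T'$-equivariant, where $T'$ acts trivially on $C$. It has the left inverse which sends $x_E$ to $r_E$ and $C$ to $1$.

The subgroup $W_0=\psi^{-1}(R)$ is $T'$-invariant and has finite index in $W$. Hence $W_0\rtimes T'$ has finite index in $Aut(L)$. Consider the composition
\[
W_0\rtimes T'\xrightarrow{\ \psi\ }R\rtimes T'\xrightarrow{\ \theta\ }Diff(X).
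\]
Since $t_E$ induces $r_E$, the left inverse shows that this composition lifts the inclusion of $W_0\rtimes T'$ in $Aut(L)$.
\end{proof}

\section{Proof of Theorem \ref{thm:class}}

We use real coefficients in this section. Let $\pi:\mathcal{X}\to B$ be a smooth $X$-bundle, with vertical tangent bundle $T_\pi$. The flat bundle of second cohomology groups splits as $H^+\oplus H^-$, where $H^+$ is any maximal positive subbundle. Flatness implies that $H^+$ and $H^-$ have opposite Pontryagin characters in positive degrees. So the degree $8$ part of the signature theorem for families \cite{at} reads
\begin{equation}\label{equ:sign}
p_1(H^+)^2-2p_2(H^+)=c\,\pi_*\mathcal{L}_3(T_\pi).
\end{equation}
Here $\mathcal{L}_3$ is the Hirzebruch class of degree $12$, and $c\neq0$ is a universal constant.

\begin{proof}[Proof of Theorem \ref{thm:class} (1)]
Suppose that a finite index subgroup $G\subset Aut(L)$ is realized by diffeomorphisms. If $b_+=1$, then Theorem \ref{thm:general} gives $b_-\le9$. We must exclude the two cases below.

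For any non-degenerate sublattice $N\subset L$, the isometries of $N$ acting trivially on $N^*/N$ extend to $L$ by the identity on $N^\perp$. Thus $G$ contains a torsion-free finite index subgroup $G_N$ of $Aut(N)$, which we may take in the identity component of $O(N\otimes\R)$.

Suppose first that $b_+\ge2$ and $b_-\ge6$. Take $N$ of signature $(2,6)$. Let $B$ be the quotient by $G_N$ of the associated Hermitian symmetric domain, so that $\dim_{\mathbb{C}}B=6$. The action of $G_N$ gives a flat $X$-bundle over $B$. Its horizontal foliation has codimension $4$ and normal bundle $T_\pi$. By Bott's theorem \cite{bott}, the Pontryagin ring of $T_\pi$ vanishes in degrees greater than $8$. In particular $\mathcal{L}_3(T_\pi)=0$.

We may take $H^+$ to be the sum of a trivial bundle and the tautological complex line bundle $\lambda$. Then \eqref{equ:sign} gives $c_1(\lambda)^4=0$. However, a power of $\lambda$ embeds $B$ in projective space, and the boundary of $B$ in its closure has dimension at most $1$ \cite{bb}. Intersecting with two general hyperplanes gives a compact $4$-dimensional subvariety of $B$. The class $c_1(\lambda)^4$ is positive on it, which is a contradiction.

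Suppose next that $b_+\ge3$ and $b_-\ge4$. Take $N$ of signature $(3,4)$. Then $G_N$ is a lattice in the split group $SO_0(3,4)$, and it acts faithfully on $X$. But every smooth action of such a lattice on a closed manifold of dimension less than $5$ has finite image \cite{bfh}.

The only remaining pairs with $2\le b_+\le b_-$ are the five listed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The five exceptional pairs have $b_2\le7$. So virtual realization forces $b_+=1$ and $7\le b_-\le9$, for one choice of orientation. The form is odd by Rokhlin's theorem, and Freedman's theorem identifies the manifold. The converse is Theorem \ref{thm:rational}.
\end{proof}

For part (2) we use a tautological class with twisted coefficients, as Kawazumi and Morita \cite{km} did for surface bundles.

\begin{proof}[Proof of Theorem \ref{thm:class} (2)]
By Theorem \ref{thm:general} we may assume that $0\le b_--b_+\le8$. It then suffices to bound $b_+$, since a smooth $X$ is determined up to homeomorphism by its rank, signature and parity.

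Put $V=L_\R$. Let $G\subset Aut(L)$ be a torsion-free finite index subgroup contained in the identity component of $O(V)$. Then $B=G\backslash Gr$ is a model for $BG$. Let $p,p'$ be the first and second Pontryagin classes of the tautological bundle $H^+$ over $B$. Borel's stability theorems \cite{bor1,bor2} say that when $b_+$ is sufficiently large, independently of $G$:
\begin{itemize}
\item[(a)] $H^*(G;\R)$ agrees with the polynomial ring $\R[p,p']$ in degrees at most $8$;
\item[(b)] $H^j(G;V')=0$ for $j\le4$ and for every non-trivial irreducible summand $V'$ of $V$, $V^{\otimes2}$ or $V^{\otimes3}$.
\end{itemize}
Suppose that these hold, and that $\pi:\mathcal{X}\to B$ realizes $G$ by a family.

Let $\omega\in V\otimes V$ be the invariant tensor dual to the intersection form. Regard it as an invariant element of $H^2(X;V)$. Since $H^3(G;V)=0$, the Serre spectral sequence shows that it extends to a class $y\in H^2(\mathcal{X};V)$.

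Write $V\otimes V=\R\omega\oplus V_0$, where $V_0$ has no trivial summand. By (a) and (b), the groups
\[
H^4(G;V_0),\qquad H^2(G;V\otimes V_0),\qquad H^0(G;V_0)
\]
all vanish. Hence $H^4(\mathcal{X};V_0)=0$. It follows that
\[
y^2=u\otimes\omega\in H^4(\mathcal{X};V\otimes V)
\]
for some $u\in H^4(\mathcal{X};\R)$. Restricting to a fibre shows that $\pi_*u=1$.

Now $y^4=u^2\otimes\omega\otimes\omega$. Since $y$ has even degree, $y^4$ is invariant under permutations of the four factors of $V^{\otimes4}$. But $\omega\otimes\omega$ changes when the two middle factors are exchanged. The difference is a non-zero invariant tensor, so it spans a direct summand of $V^{\otimes4}$. We conclude that $u^2=0$.

Since $H^2(G;V)=0$, the space $H^4(\mathcal{X};\R)$ is spanned by $u$ and $\pi^*p$. It contains both $p_1(T_\pi)$ and the Euler class $e(T_\pi)$. As $T_\pi$ has rank $4$, we have $p_2(T_\pi)=e(T_\pi)^2$ and $p_3(T_\pi)=0$. Therefore
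\[
\mathcal{L}_3(T_\pi)=\alpha\,u\,\pi^*p^2+\beta\,\pi^*p^3
\]
for some real numbers $\alpha,\beta$. Equation \eqref{equ:sign} becomes $p^2-2p'=c\alpha p^2$, which contradicts (a).
\end{proof}

\end{document}
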